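\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\ve{\varepsilon}
\def\de{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{The sharp modulus of continuity for prescribed Jacobians, divergences and separated nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, in dimension at least two, all positive densities with modulus of continuity $\omega$ are Jacobians
of $C^1$ diffeomorphisms (or of Lipschitz maps) exactly when
$\int_0\omega(t)/(t\ln\ln(1/t))\de t<\infty$. In particular, Dini's condition is not optimal. The same criterion
governs the equation $\dv v=f$ and gives the sharp form of the Burago--Kleiner discrepancy test for separated nets.

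We also show that the constants in the $L_1$ inequalities of Ornstein and Korn for trigonometric polynomials of
degree $N$ have order $\ln N/\ln\ln N$. The lower bounds for the linear problems grow out of the $L_1$-estimate for combinations of
products of independent random variables.
\end{abstract}

\section{Introduction and Main Results}

Let $d\geq 2$ and $\T^d=\R^d/\Z^d$. By a \emph{modulus} we mean a continuous, concave, nondecreasing function
$\omega$ on $[0,\infty)$ which vanishes exactly at $0$. We write $f\in C^\omega$ if $f$ is a real function on $\T^d$
and $|f(x)-f(y)|\leq C\omega(|x-y|)$ for some $C$. For a positive $f$ with mean one consider the equation
\begin{equation}
\label{jac}
\det Du=f.
\end{equation}
Moser \cite{Mo} solved it for smooth $f$. Dacorogna and Moser \cite{DM} treated H\"older data and asked whether
continuity of $f$ is enough for a $C^1$ solution. Dini's condition $\int_0^1\omega(t)/t\de t<\infty$ is enough, see
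Rivi\`ere and Ye \cite{RY}. On the other hand, Burago and Kleiner \cite{BK1} and McMullen \cite{Mc} found densities,
continuous in \cite{BK1}, for which there is no bi-Lipschitz solution. Stronger examples were given in
\cite{DKK,DK}; for sign-changing data and Sobolev maps see the recent paper \cite{HJ}.

As far as we know, the borderline between the positive and the negative results has remained unknown. We show that it
is given by the condition
\begin{equation}
\label{cond}
\int_0^{1/16}\frac{\omega(t)}{t\,\ln\ln(1/t)}\de t<\infty .
\end{equation}

\begin{thm}
\label{thm_jac}
Let $d\geq2$ and let $\omega$ be a modulus.

{\rm (a)} If \eqref{cond} holds, then every positive $f\in C^\omega$ with mean one is the Jacobian of a $C^1$
diffeomorphism of $\T^d$.

{\rm (b)} If \eqref{cond} fails, then there is $f\in C^\omega$ with mean one and $\frac12\leq f\leq\frac32$ such that
on no ball does a Lipschitz map satisfy \eqref{jac} almost everywhere.
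\end{thm}

\noindent
{\bf Remark.} Let $\omega(t)=(\ln\frac1t)^{-1}(\ln\ln\frac1t)^{-p}$ for small $t$. Dini's condition requires $p>1$,
while \eqref{cond} holds for all $p>0$ and fails for $p=0$. In part (b) the map need not be injective. Boundary value
problems are not considered in this paper.

\medskip

The linearization of \eqref{jac} is the equation $\dv v=f$. For Dini continuous $f$ with mean zero the field
$\nabla\Delta^{-1}f$ is a $C^1$ solution, whereas for continuous $f$ there may be no Lipschitz solution
\cite{Pr,Mc,BB}. The threshold turns out to be the same.

\begin{thm}
\label{thm_div}
Let $d\geq2$ and let $\omega$ be a modulus.

{\rm (a)} If \eqref{cond} holds, then every $f\in C^\omega$ with mean zero is the divergence of a $C^1$ vector field on
$\T^d$.

{\rm (b)} If \eqref{cond} fails, then some $f\in C^\omega$ with mean zero is not the divergence of a Lipschitz vector
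field on $\T^d$.
\end{thm}

The divergence equation is dual to Ornstein's non-inequality \cite{Or}. Let $K_N$ and $K_N'$ be the best constants in
\[
\|\partial_1\partial_2P\|_1\leq K_N\big(\|\partial_1^2P\|_1+\|\partial_2^2P\|_1\big),\qquad
\|Dw\|_1\leq K_N'\|Dw+(Dw)^T\|_1,
\]
where $P\colon\T^2\to\R$ and $w\colon\T^d\to\R^d$ are trigonometric polynomials of degree at most $N$. Kazaniecki and
Wojciechowski \cite{KW} proved that $c(\ln N)^{1/2}\leq K_N\leq C\ln N$, left the true order open and conjectured that
the optimal exponent is one. We find that every smaller exponent is admissible in the lower bound, but the exponent one
is not.

\begin{thm}
\label{thm_bern}
There are $0<c<C<\infty$, depending only on $d$, such that for $N\geq16$ both $K_N$ and $K_N'$ lie between
$c\ln N/\ln\ln N$ and $C\ln N/\ln\ln N$.
\end{thm}

Equation \eqref{jac} has a well-known counterpart at large scales. A set $Y\subset\R^d$ is a \emph{separated net} if
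the distances between its points are bounded below and the function $\mathrm{dist}(\cdot,Y)$ is bounded. It is
\emph{rectifiable} if there is a bi-Lipschitz bijection of $Y$ onto $\Z^d$. Nonrectifiable nets were constructed in
\cite{BK1,Mc}, in answer to a question of Furstenberg and Gromov. Say that $Y$ has \emph{discrepancy $O(\omega)$} if,
for some $C$,
\[
\big|\#(Y\cap Q)-R^d\big|\leq C\omega(1/R)R^d\quad\mbox{for all cubes $Q$ of side $R\geq1$}
\]
(cubes are always parallel to the axes). The criterion of Burago and Kleiner \cite{BK2}, extended to all dimensions in
\cite{ACG}, shows that such a net is rectifiable when $\omega$ satisfies Dini's condition.

\begin{thm}
\label{thm_nets}
Let $d\geq2$ and let $\omega$ be a modulus. All separated nets in $\R^d$ with discrepancy $O(\omega)$ are rectifiable if
and only if \eqref{cond} holds.
\end{thm}

Our lower bounds for the linear problems rest on the absence of cancellation in combinations of products of independent random variables. Damek,
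Lata{\l}a, Nayar and Tkocz \cite{DLNT} established it in every $L_p$, and also for partial sums of perpetuities. We
quote the case $p=1$, which is due to Lata{\l}a \cite{La}.

\begin{thm}[\cite{La,DLNT}]
\label{thm_prod}
Let $X,X_1,X_2,\ldots$ be i.i.d.\ nonnegative nonconstant random variables with mean one, $R_0=1$ and
$R_k=X_1\cdots X_k$. There is $c_X>0$ such that $\E|\sum_{k=0}^n a_kR_k|\geq c_X\sum_{k=0}^n|a_k|$ for all $n$ and all
real $a_0,\ldots,a_n$.
\end{thm}

For the divergence we apply this to Riesz products whose factors oscillate alternately in two perpendicular directions.
Riesz products were used against $L_1$ estimates in \cite{W}, and together with Theorem \ref{thm_prod} in \cite{KW}.
We follow that scheme, but with frequency ratios of order $k^2$, so that $n$ factors occupy about $n\ln n$ dyadic scales.
This is where the iterated logarithm comes from.

For the Jacobian the density is a partial sum of a
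perpetuity, it is tested against products of mean one factors, and an induction shows that each term adds a fixed amount,
whatever has been accumulated before. We combine this with the idea, taken from \cite{BK1,Mc}, of following a direction
of almost maximal stretching.

The matching upper bound comes from freezing the direction of a matrix-valued function and paying for its changes by the
strict convexity of the Euclidean norm. This is dual to the device in Uchiyama's construction \cite{U}, and is related to
the structure theorems of \cite{Al,DR}. The new ingredient is Lemma \ref{lem:symbol}: once the direction is frozen, a
whole block of dyadic scales costs only a constant.

\medskip

Sections \ref{sec:div} and \ref{sec:jac} contain the negative parts of Theorems \ref{thm_jac}--\ref{thm_bern}, and
Section \ref{sec:upper} the positive ones. Theorem \ref{thm_nets} is deduced in Section \ref{sec:nets}.

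We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and scalar product, also on matrices, and
$\|A\|$ for the operator norm. Constants $c,C$ may change from line to line. We put
$\hat g(\xi)=\int g(x)e^{-ix\cdot\xi}\de x$ and fix two radial functions on $\R^d$. The first is a smooth probability
density $\varphi$, positive exactly on the open unit ball. The second is a real Schwartz function $\psi$ with
$\hat\psi=1$ for $|\xi|\leq1$ and $\hat\psi=0$ for $|\xi|\geq2$. As usual $\varphi_t=t^{-d}\varphi(\cdot/t)$, and
similarly for $\psi_t$. For a matrix field $\mu$ let $(\dv\mu)_i=\sum_j\partial_j\mu_{ij}$. For smooth $g,\mu$ and
Lipschitz $v$ on $\T^d$, integration by parts gives
\begin{equation}
\label{dual}
\nabla g=\dv\mu\quad\Longrightarrow\quad\int g\dv v=\int\langle\mu,Dv\rangle .
\end{equation}

\section{Lower bound for the divergence}
\label{sec:div}

We first put \eqref{cond} in a discrete form.

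\begin{lem}
\label{lem:series}
Let $\alpha>0$ and $\theta_s:=\exp(-\alpha s2^s)$, $s\geq1$. Then \eqref{cond} holds if and only if
$\sum_s2^s\omega(\theta_s)<\infty$. If \eqref{cond} fails, then the numbers
$a_s:=\omega(\theta_s^2)-\omega(\theta_{s+1}^2)\geq0$ satisfy
\begin{equation}
\label{as}
\sum_sa_s<\infty,\qquad\sum_s2^sa_s=\infty,\qquad
\sum_sa_s\min\{1,t/\theta_s\}\leq C\omega(t)\ \mbox{ for }t>0.
\end{equation}
\end{lem}

\begin{proof}
For large $s$ the integral of $1/(t\ln\ln(1/t))$ over $[\theta_{s+1},\theta_s]$ is comparable to $2^s$. As $\omega$ is
monotone, this gives the first claim. If \eqref{cond} fails, the first claim with $2\alpha$ yields
\[
\sum_s2^{s+1}a_s\geq\sum_r2^r\sum_{s\geq r}a_s=\sum_r2^r\omega(\theta_r^2)=\infty .
\]
The series $\sum a_s$ telescopes, and its part with $\theta_s^2\leq t$ is at most $\omega(t)$. If $t<\theta_s^2$, then
concavity gives $a_st/\theta_s\leq t\omega(\theta_s^2)/\theta_s\leq\theta_s\omega(t)$, and $\sum\theta_s<\infty$.
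\end{proof}

By \eqref{as}, if functions $h_s$ on $\T^d$ are bounded by $C$ and $(C/\theta_s)$-Lipschitz, then
$\sum a_sh_s\in C^\omega$.

Let $q\geq16$ be an integer, $q_k:=qk^2$, $\lambda_1:=1$ and $\lambda_{k+1}:=q_k\lambda_k$. Note that
$\ln\lambda_k\leq Ck\ln k$. For $x\in\T^2$ let $y_k=x_1$ if $k$ is odd and $y_k=x_2$ if $k$ is even, and define
\[
\bar R_0:=1,\qquad\bar R_k(x):=\prod_{j=1}^k\Big(1+\frac12\cos(2\pi\lambda_jy_j)\Big).
\]

\begin{lem}
\label{lem:riesz}
If $q$ is large enough, then $\|\sum_kb_k\bar R_k\|_1\geq c\sum_k|b_k|$ for every finite real sequence $(b_k)$.
\end{lem}

\begin{proof}
We use a coupling in place of Meyer's transference theorem \cite{Me}. Let $\{\cdot\}$ denote the fractional part. The
numbers $j_k=\lfloor q_k\{\lambda_ky_k\}\rfloor$ are distinct digits in the mixed radix expansions of $x_1$ and $x_2$.
Hence they are independent, and $j_k$ is uniform on $\{0,\ldots,q_k-1\}$. Let $U_k$ be further independent variables,
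uniform on $[0,1]$. Then $V_k=(j_k+U_k)/q_k$ are i.i.d.\ uniform on $[0,1]$, and $|V_k-\{\lambda_ky_k\}|\leq1/q_k$.

Let $R_k$ be the products of $X_k=1+\frac12\cos(2\pi V_k)$. The function $\ln(1+\frac12\cos 2\pi t)$ is
$2\pi$-Lipschitz, so $|\ln(\bar R_k/R_k)|\leq2\pi\sum_j1/q_j\leq11/q$. Thus
$\E|\bar R_k-R_k|\leq e^{11/q}-1\leq c_X/2$ for large $q$, and Theorem \ref{thm_prod} gives the claim with $c=c_X/2$.
\end{proof}

Fix such a $q$ and put
\[
\delta_k:=\bar R_k-\bar R_{k-1}=\tfrac12\bar R_{k-1}\cos(2\pi\lambda_ky_k),\qquad
G_n:=\sum_{k=1}^n(-1)^{k+1}\delta_k .
\]
The spectrum of $\delta_k$ in $\Z^2$ lies within distance $2\lambda_{k-1}\leq\lambda_k/8$ of $\pm\lambda_ke_1$ for odd $k$,
and of $\pm\lambda_ke_2$ for even $k$ (here $\lambda_0=0$). In particular $\int\bar R_k=1$ and $\|\delta_k\|_1\leq1$.

\begin{prop}
\label{prop:G}
For $0\leq l<n$ we have $\|G_n-G_l\|_1\geq c(n-l)$. There are trigonometric polynomials $\Phi_n$ on $\T^2$, of degree at
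most $2\lambda_n$, such that
\begin{equation}
\label{Phi}
\|\Delta\Phi_n\|_1+\|\partial_1\partial_2\Phi_n\|_1+\|(\partial_1^2-\partial_2^2)\Phi_n-G_n\|_1\leq C.
\end{equation}
Moreover, $|\int_{\T^d}G_n\dv v|\leq C\|Dv\|_\infty$ for every Lipschitz field $v$ on $\T^d$.
\end{prop}

\begin{proof}
In $G_n-G_l$ each of $\bar R_l,\ldots,\bar R_n$ has a coefficient of modulus at least one, so the first claim follows from
Lemma \ref{lem:riesz}.

Let $\phi_k=\partial_1^{-2}\delta_k$ for odd $k$ and $\phi_k=\partial_2^{-2}\delta_k$ for even $k$. Recall the inequalities
of Bernstein and Bohr for a trigonometric polynomial $p$ of one variable: $\|p'\|_1\leq C\lambda\|p\|_1$ if the spectrum
lies in $[-\lambda,\lambda]$, and $\lambda\|p\|_1\leq C\|p'\|_1$ if it avoids $(-\lambda,\lambda)$. One second order
derivative of $\phi_k$ equals $\delta_k$. By these inequalities the other two have $L_1$-norm at most
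$C\lambda_{k-1}/\lambda_k\leq C/k^2$. Since $\sum_{k\leq n}\delta_k=\bar R_n-1$ has norm at most $2$, the polynomial
$\Phi_n=\sum_{k\leq n}\phi_k$ satisfies \eqref{Phi}.

Regard $g=(\partial_1^2-\partial_2^2)\Phi_n$ as a function on $\T^d$. Then $\partial_jg=0$ for $j>2$, and
\[
\partial_1g=\partial_1\Delta\Phi_n-2\partial_2(\partial_1\partial_2\Phi_n),\qquad
\partial_2g=2\partial_1(\partial_1\partial_2\Phi_n)-\partial_2\Delta\Phi_n .
\]
So $\nabla g=\dv\mu$ with $\|\mu\|_1\leq C$. The last claim follows from \eqref{dual} and \eqref{Phi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_div}(b)]
Let $g_s=G_{2^{s+1}}-G_{2^s}$. Define $h_s$ by applying to $\sgn g_s$ the Fourier multiplier
\[
\hat\psi\big(\xi/(2\lambda_{2^{s+1}})\big)-\hat\psi\big(\xi/(2\lambda_{2^s})\big),\qquad\xi\in\Z^d .
\]
It equals $1$ on the spectrum of $\delta_k$ for $2^s<k\leq2^{s+1}$, and it vanishes at $0$ and on the spectra of all other
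$\delta_k$. Also $|h_s|\leq C$, and $h_s$ is $C\lambda_{2^{s+1}}$-Lipschitz. Choose $\alpha$ in Lemma \ref{lem:series} so
that $\lambda_{2^{s+1}}\leq1/\theta_s$ for all $s\geq1$. Then $f=\sum_sa_sh_s$ belongs to $C^\omega$, has mean zero, and
\[
\int fG_{2^{S+1}}=\sum_{s\leq S}a_s\|g_s\|_1\geq c\sum_{s\leq S}2^sa_s\longrightarrow\infty .
\]
By Proposition \ref{prop:G}, $f$ is not the divergence of a Lipschitz field.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm_bern}]
Take the largest $n$ with $4\lambda_n\leq N$. Then $n\geq c\ln N/\ln\ln N$. The polynomial
$P(x)=\Phi_n(x_1+x_2,x_1-x_2)$ has degree at most $N$, and this substitution preserves Haar measure. Proposition
\ref{prop:G} gives $\|\partial_1^2P\|_1+\|\partial_2^2P\|_1\leq C$ and $\|\partial_1\partial_2P\|_1\geq cn-C$. For $K_N'$
take $w=(\partial_1P,-\partial_2P,0,\ldots,0)$. The only nonzero entries of $Dw+(Dw)^T$ are $2\partial_1^2P$ and
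$-2\partial_2^2P$. This settles large $N$, and for the remaining $N$ it suffices that $K_N,K_N'>0$.
\end{proof}

\section{Lower bound for the Jacobian}
\label{sec:jac}

The direction in which a solution of \eqref{jac} stretches most is not known in advance. We therefore prepare, at every
step, a pair of perpendicular factors for each direction from a fine net, and let the solution select the pair.

For a bounded function $E$ on $\R^d$ put
\[
\|E\|_{-1}:=\sup\Big\{\Big|\int E\zeta\Big|\colon\ \zeta\in W^{1,1}(\R^d),\ \|\nabla\zeta\|_1\leq1\Big\}.
\]
Then $\|E(t\,\cdot)\|_{-1}=\|E\|_{-1}/t$. By Poincar\'e's inequality,
\begin{equation}
\label{osc}
\|E\|_{-1}\leq Cr\|E\|_\infty\quad\mbox{if $E$ has mean zero on each cube of a grid of mesh $r$.}
\end{equation}

Let $n$ be an integer, large in terms of $d$, and set
\[
m:=n^2,\qquad M:=m^{d+2},\qquad\rho:=M^{-9},\qquad N(n):=\rho^{-n}=n^{18(d+2)n}.
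\]
Let $\mathcal K=\{k\in\Z^d\colon\max_i|k_i|=m\}$. Then $\#\mathcal K\leq(3m)^d$, and every unit vector is within $C/m$ of
some $k/|k|$. For $k\in\mathcal K$ choose a primitive vector $\sigma_k\in\Z^d$, perpendicular to $k$, whose coordinates
are at most $m$ in modulus and whose first nonzero coordinate is positive. One may take a multiple of
$(k_2,-k_1,0,\ldots,0)$, or $e_1$ if $k_1=k_2=0$. Any two of the $\sigma_k$ are equal or linearly independent.

Choose disjoint arcs $I_k\subset\R/\Z$ of length $3/M$. Let $b_k\colon\R/\Z\to[0,1]$ be $M$-Lipschitz, zero outside $I_k$
and equal to one on its middle third. Let $w_k$ be the tent function of height $2M$ over this middle third, so that
$\int w_k=1$. Define
\[
\beta_k(x):=b_k(M^2\sigma_k\cdot x),\qquad\gamma_k(x):=\cos(2\pi M^6k\cdot x),
\]
\[
X:=\prod_k(1-\beta_k),\qquad B:=\sum_k\gamma_k\beta_k\prod_{l\neq k}(1-\beta_l).
\]
Then $X\geq0$, $X+|B|\leq1$, and both functions are $CM^7$-Lipschitz. We run the perpetuity recursion
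\[
S_0:=0,\qquad S_{j+1}(x):=X(\rho^{-j}x)S_j(x)+B(\rho^{-j}x),\quad0\leq j<n,
\]
and put $h_n:=S_n-\int_{\T^d}S_n$. By induction $|S_j|\leq1$, and step $j$ adds at most $CM^7\rho^{-j}$ to the Lipschitz
constant. Hence
\begin{equation}
\label{hn}
h_n\mbox{ is $\Z^d$-periodic, has mean zero, is bounded by $2$ and is $N(n)$-Lipschitz.}
\end{equation}

For $z\in\R^d$ and $k\in\mathcal K$ we use the weight
\[
W(x)=W_{z,k}(x):=\varphi(x-z)\,w_k(M^2\sigma_k\cdot x).
\]
The test function $W\gamma_k=W(1+\gamma_k)-W$ is a difference of two consecutive products, like $\delta_k$ in Section
\ref{sec:div}. Direct differentiation and \eqref{osc} give
\begin{equation}
\label{W}
\begin{gathered}
\|\nabla W\|_1\leq CM^5,\qquad\|\nabla(W\gamma_k)\|_1\leq CM^8,\\
\|w_k(M^2\sigma_k\cdot x)-1\|_{-1}\leq C/M,\qquad\|\gamma_k\|_{-1}+\|\gamma_k^2-\tfrac12\|_{-1}\leq CM^{-6}.
\end{gathered}
\end{equation}
In particular $\int W$, $\int W\gamma_k$ and $\int W\gamma_k^2$ are within $C/M$ of $1$, $0$ and $\frac12$, respectively.

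\begin{lem}
\label{lem:corr}
For all $z\in\R^d$, $k\in\mathcal K$ and $0\leq j<n$ we have $\int W(x)\gamma_k(x)h_n(\rho^jx)\de x\geq\frac14$.
\end{lem}

\begin{proof}
Consider the sets $Z_{i,l}=\{x\colon M^2\rho^{-i}\sigma_l\cdot x\in I_l\}$, where $0\leq i<n$, $l\in\mathcal K$ and
$(i,l)\neq(0,k)$. Suppose that $W(x)>0$ and $x$ lies in none of them. Then $X(x)=0$ and $B(x)=\gamma_k(x)$, while
$X(\rho^{-i}x)=1$ and $B(\rho^{-i}x)=0$ for $1\leq i<n$. Therefore $S_n(\rho^jx)=\gamma_k(x)$.

We claim that $\int_{Z_{i,l}}W\leq C/M$. For $i\geq1$ the set $Z_{i,l}$ has density $3/M$ and period $M^{-11}$, so this
follows from \eqref{osc} and \eqref{W}. Let $i=0$. If $\sigma_l=\sigma_k$, the integral vanishes because the arcs are
disjoint. Otherwise $\sigma_k\cdot x$ and $\sigma_l\cdot x$, taken modulo one, are independent uniform variables on
$\T^d$. So the function $w_k(M^2\sigma_k\cdot x)\mathbf 1_{Z_{0,l}}(x)$ has mean $3/M$. It has period $M^{-2}$ and is
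bounded by $2M$, and \eqref{osc} gives the claim again.

The number of sets is at most $n(3m)^d$, so the integral in the lemma is at least $\frac12-Cnm^d/M\geq\frac12-C/m$.
\end{proof}

In the rest of this section constants may depend on $L$ as well as on $d$.

\begin{lem}
\label{lem:step}
Let $u\colon\R^d\to\R^d$ be $L$-Lipschitz and $z\in\R^d$. There are $k\in\mathcal K$ and $z'$ with $|z'-z|\leq1$ such that
\[
\|Du*\varphi_\rho(z')\|\geq\|Du*\varphi(z)\|+c\Big|\int W_{z,k}\gamma_k\det Du\Big|-\frac Cm .
\]
\end{lem}

\begin{proof}
Let $\Lambda_0=\|Du*\varphi(z)\|$. Choose $k\in\mathcal K$ and a unit vector $\eta$ such that
$\langle(Du*\varphi)(z)k/|k|,\eta\rangle\geq\Lambda_0-C/m$. We rotate the coordinates in the domain and in the target so that
$k/|k|=\eta=e_1$, and we assume that $u(z)=0$. Now $\gamma_k$ depends only on $x_1$, while the factor
$w=w_k(M^2\sigma_k\cdot x)$ does not depend on $x_1$. Put $\tilde u=u*\varphi_\rho$ and $A=D\tilde u$. Let
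$\Lambda=\|A(z')\|\leq L$ be the maximum of $\|A\|$ on the closed unit ball around $z$.

By \eqref{W} and the bound $|\tilde u-u|\leq L\rho$,
\[
\int WA_{11}=-\int w\,\tilde u_1\,\partial_1\varphi(\cdot-z)\geq-\int u_1\,\partial_1\varphi(\cdot-z)-\frac CM
\geq\Lambda_0-\frac Cm .
\]
Consequently
\begin{equation}
\label{deficit}
\int W(\Lambda-A_{11})\leq\Lambda-\Lambda_0+C/m .
\end{equation}
On the support of $W$ the first row and the first column of $A$ have length at most $\Lambda$. So both
$\sum_{j>1}A_{1j}^2$ and $\sum_{j>1}A_{j1}^2$ are at most $2L(\Lambda-A_{11})$. Let $A'=(A_{ij})_{i,j>1}$. Every term of
$\det A-A_{11}\det A'$ contains a product $A_{1j}A_{i1}$ with $i,j>1$. Hence, on that support,
\begin{equation}
\label{lin}
|\det A-\Lambda\det A'|\leq C(\Lambda-A_{11}).
\end{equation}

For Lipschitz functions $g_1,\ldots,g_d$ and a compactly supported Lipschitz $\zeta$ we have the standard identity
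\[
\int\zeta\det D(g_1,g_2,\ldots,g_d)=-\int g_1\det D(\zeta,g_2,\ldots,g_d).
\]
We use it twice. First, $\gamma_k=\partial_1S$ for a function $S$ of $x_1$ with $|S|\leq M^{-6}$, and
$\gamma_k\det A'=\det D(S,\tilde u_2,\ldots,\tilde u_d)$. Thus
\[
\Big|\int W\gamma_k\det A'\Big|\leq CM^{-6}\|\nabla W\|_1\leq C/M .
\]
Second, replacing the components of $u$ by those of $\tilde u$ one at a time, we get
\[
\Big|\int W\gamma_k(\det Du-\det A)\Big|\leq C\rho\|\nabla(W\gamma_k)\|_1\leq C/M .
\]
With \eqref{deficit} and \eqref{lin} these bounds give $|\int W\gamma_k\det Du|\leq C(\Lambda-\Lambda_0+C/m)$.
\end{proof}

Iterating the lemma, we see that the contributions of the $n$ terms add up.

\begin{prop}
\label{prop:gain}
Let $u\colon\R^d\to\R^d$ be $L$-Lipschitz, $z\in\R^d$ and $a\geq0$. Suppose that
\[
\det Du=ah_n+F+E\quad\mbox{a.e.\ on }B(z,2),
\]
where $F$ is $L$-Lipschitz, $|F|\leq L$ and $\|E\|_{-1}\leq L/N(n)$. Then for some $z'\in B(z,2)$,
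\[
\|Du*\varphi_{1/N(n)}(z')\|\geq\|Du*\varphi(z)\|+cna-C/n .
\]
\end{prop}

\begin{proof}
Start with $z_0=z$. Given $z_j$ with $j<n$, apply Lemma \ref{lem:step} to the map $\rho^{-j}u(\rho^j\,\cdot)$ at the point
$\rho^{-j}z_j$. In the original variables this produces a point $z_{j+1}$ with $|z_{j+1}-z_j|\leq\rho^j$, and it uses the
Jacobian only on $B(z_j,\rho^j)\subset B(z,2)$. By \eqref{W},
\[
\Big|\int W\gamma_kF(\rho^j\,\cdot)\Big|\leq CM^{-6}M^5,\qquad
\Big|\int W\gamma_kE(\rho^j\,\cdot)\Big|\leq CM^8\rho^{n-j}\leq C/M .
\]
Together with Lemma \ref{lem:corr} this yields
\[
\|Du*\varphi_{\rho^{j+1}}(z_{j+1})\|\geq\|Du*\varphi_{\rho^j}(z_j)\|+ca-C/m .
\]
It remains to sum over $j$ and recall that $m=n^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_jac}(b)]
Take $a_s$ from Lemma \ref{lem:series} with $\alpha=36(d+2)$. Choose $s_0$ so large that $n=2^s$ is admissible above for
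$s\geq s_0$, and $\sum_{s\geq s_0}a_s\leq\frac14$. Define
\begin{equation}
\label{ts}
t_{s_0}:=1,\qquad t_{s+1}:=t_s/N(2^s).
\end{equation}
The numbers $1/t_s$ are integers and $t_{s+1}\geq\theta_s$. By \eqref{hn} and \eqref{as} the function
\[
f(x):=1+\sum_{s\geq s_0}a_sh_{2^s}(x/t_s)
\]
belongs to $C^\omega$, has mean one and lies between $\frac12$ and $\frac32$.

Suppose that a Lipschitz map $u$ solves \eqref{jac} on a ball, and extend it to a Lipschitz map on $\R^d$. Write
$f(t_sx)=a_sh_{2^s}(x)+F(x)+E(x)$, where $F$ collects the constant and the terms with smaller indices, and $E$ those with
larger indices. Then $F$ is $1$-Lipschitz, $|F|\leq\frac32$, and $\|E\|_{-1}\leq C/N(2^s)$ by \eqref{osc}.

Start from the centre of the ball, at an index $s$ for which $4t_s$ is less than the radius. Proposition \ref{prop:gain},
applied successively to the maps $u(t_s\,\cdot)/t_s$, gives points with $|x_{s+1}-x_s|\leq2t_s$ and
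\[
\|Du*\varphi_{t_{s+1}}(x_{s+1})\|\geq\|Du*\varphi_{t_s}(x_s)\|+c2^sa_s-C2^{-s}.
\]
All the balls $B(x_s,2t_s)$ lie in the original one, and $c,C$ do not depend on $s$. Since $\sum2^sa_s=\infty$, this
contradicts the boundedness of $Du$.
\end{proof}

\section{Upper bounds}
\label{sec:upper}

Let $g\in L_1(\R^d)$ and $\mu\in L_1(\R^d;\R^{d\times d})$ satisfy
\begin{equation}
\label{gmu}
\nabla g=\dv\mu,\qquad\mbox{that is,}\qquad\hat g(\xi)\xi=\hat\mu(\xi)\xi .
\end{equation}
We denote by $P_t$ the Poisson semigroup, with symbol $e^{-t|\xi|}$. Let $\mathcal A$ be the Banach algebra of Fourier
transforms of complex measures $\tau$, with the norm $\int(1+|x|)^{d+1}\de|\tau|$. In this section $M\geq2$ is a real
number and $\Psi:=\psi_{1/M}-\psi$.

\begin{lem}
\label{lem:symbol}
There are $C,\kappa\geq1$, depending only on $d$, with the following property. Let $\nu$ be a real matrix with $|\nu|=1$,
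and put $\lambda=\langle\mu,\nu\rangle$ and $e=\mu-\lambda\nu$. If \eqref{gmu} holds, then
\[
\hat\Psi\hat g=T\hat\lambda+\sum_{i,j}T_{ij}\widehat{P_{1/M}e_{ij}},\qquad\mbox{where }
\|T\|_{\mathcal A}\leq C,\quad\|T_{ij}\|_{\mathcal A}\leq CM^\kappa .
\]
\end{lem}

\begin{proof}
For $\xi\neq0$ let $\Pi_\xi$ be the orthogonal projection onto $\xi^\perp$. Write $\nu\xi=a\xi+r$, where
$a=\xi\cdot\nu\xi/|\xi|^2$ and $r=\Pi_\xi\nu\xi$. By \eqref{gmu},
\begin{equation}
\label{split}
\hat g=a\hat\lambda+|\xi|^{-2}\,\xi\cdot\hat e\xi,\qquad\hat\lambda r=-\Pi_\xi\hat e\xi .
\end{equation}
Let $z_1,\ldots,z_d$ be the complex eigenvalues of $\nu$, with multiplicities. Note that $|z_j|\leq1$. Put
\[
L_j:=\nu\xi-z_j\xi\in\mathbb C^d,\qquad\Gamma_j:=e^{-|L_j|^2},\qquad H:=\prod_{j=1}^d(1-\Gamma_j),\qquad
T:=\hat\Psi a(1-H).
\]

We first estimate $T$. The function $\Gamma_j$ and the components of $L_j\Gamma_j$ are compositions of fixed Schwartz
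functions on $\R^{2d}$ with a real linear map of norm at most $2$. So they are Fourier transforms of images of fixed
measures under the adjoint map, and their norms in $\mathcal A$ are at most $C$. The same bound holds for
$\hat\Psi=\hat\psi(\xi/M)(1-\hat\psi(\xi))$. It also holds for the components of $\hat\Psi\xi/|\xi|^2$, because
\[
(1-\hat\psi(\xi))\frac{\xi}{|\xi|^2}=\sum_{k\geq0}2^{-k}\chi(2^{-k}\xi),\qquad
\chi(\xi):=\big(\hat\psi(\xi/2)-\hat\psi(\xi)\big)\frac{\xi}{|\xi|^2}\in C_c^\infty .
\]
Since $a=z_j+\xi\cdot L_j/|\xi|^2$ for every $j$, we have
\[
T=\sum_{j=1}^d\Big(z_j\hat\Psi\Gamma_j+\frac{\hat\Psi\xi}{|\xi|^2}\cdot L_j\Gamma_j\Big)\prod_{i<j}(1-\Gamma_i),
\]
and therefore $\|T\|_{\mathcal A}\leq C$.

Next we divide $H$ by $r$. We have $1-\Gamma_j=|L_j|^2\int_0^1e^{-t|L_j|^2}\de t$ and $|L_j|^2=|r|^2+|a-z_j|^2|\xi|^2$.
In the expansion of $\prod_j|L_j|^2$ every term contains the factor $r\cdot r$, except for $|\xi|^{2d}\det(\nu-aI)^2$.
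Since $(\nu-aI)\xi=r$, we also have
\[
\det(\nu-aI)=|\xi|^{-2}\,\xi\cdot\mathrm{adj}(\nu-aI)\,r .
\]
It follows that $H=V\cdot r$ for a vector function $V$ which is smooth for $\xi\neq0$. Each derivative of $V$ grows at most
polynomially on $\{|\xi|\geq1\}$, uniformly in $\nu$. Now \eqref{split} gives
\[
\hat\Psi\hat g-T\hat\lambda=\hat\Psi\big(|\xi|^{-2}\,\xi\cdot\hat e\xi-aV\cdot\Pi_\xi\hat e\xi\big).
\]
Let $T_{ij}$ be the coefficient of $\hat e_{ij}$ on the right, multiplied by $e^{|\xi|/M}$. It is supported in
$\{1\leq|\xi|\leq2M\}$, and its derivatives of order at most $2d+2$ are bounded by $C$ times a fixed power of $M$. Its
inverse Fourier transform is thus at most $CM^\kappa(1+|x|)^{-2d-2}$ in modulus, for a suitable $\kappa$.
\end{proof}

\begin{lem}
\label{lem:block}
If \eqref{gmu} holds, then
\[
\|g*\Psi\|_1\leq C\|\mu\|_1+CM^\kappa\|\mu\|_1^{1/2}\big(\|P_{1/M}\mu\|_1-\|P_1\mu\|_1\big)^{1/2}.
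\]
\end{lem}

\begin{proof}
Let $\mu'=P_{1/M}\mu$ and let $p$ be the kernel of $P_{1-1/M}$, so that $p*\mu'=P_1\mu$. Since $p(x)$ is comparable to
$(1+|x|)^{-d-1}$, every measure $\tau$ satisfies $p*|\tau|\leq C\|\hat\tau\|_{\mathcal A}\,p$. By Lemma \ref{lem:symbol},
for every $x$ and every unit matrix $\nu$,
\[
(p*|g*\Psi|)(x)\leq C(p*|\mu|)(x)+CM^\kappa\big(p*|\mu'-\langle\mu',\nu\rangle\nu|\big)(x).
\]
For a given $x$ choose $\nu$ with $\langle P_1\mu(x),\nu\rangle=|P_1\mu(x)|$. We have
$|\mu'-\langle\mu',\nu\rangle\nu|^2\leq2|\mu'|(|\mu'|-\langle\mu',\nu\rangle)$. By the Cauchy--Schwarz inequality the last
convolution is at most
\[
\big(2(p*|\mu'|)(x)\big)^{1/2}\big((p*|\mu'|)(x)-|P_1\mu(x)|\big)^{1/2}.
\]
This bound no longer involves $\nu$. Integrate in $x$ and apply the Cauchy--Schwarz inequality once more.
\end{proof}

\begin{prop}
\label{prop:band}
Let $N\geq16$, $R>0$, and let $F$ be a bounded real function on $\R^d$ with spectrum in $\{R\leq|\xi|\leq NR\}$. There is a
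smooth field $v$ with $\dv v=F$ and
\[
\|Dv\|_\infty+\frac{\|D^2v\|_\infty}{NR}\leq C\frac{\ln N}{\ln\ln N}\|F\|_\infty ,
\]
where $C$ depends only on $d$. If $F$ is $\Z^d$-periodic, then $v$ can be chosen $\Z^d$-periodic.
\end{prop}

\begin{proof}
We first show that \eqref{gmu} implies
\begin{equation}
\label{L1}
\|g*(\psi_{1/N}-\psi)\|_1\leq C\frac{\ln N}{\ln\ln N}\|\mu\|_1 .
\end{equation}
For bounded $N$ this is Lemma \ref{lem:block} with $M=N$. For large $N$ let $n=\lceil4\kappa\ln N/\ln\ln N\rceil$ and
$M=N^{1/n}$. Then $M\geq2$ and $M^\kappa\leq(\ln N)^{1/4}\leq\sqrt n$. Equation \eqref{gmu} is invariant under dilations, so
we may apply Lemma \ref{lem:block} at the scales $M^{-j}$, $0\leq j<n$. The differences
$\|P_{M^{-j-1}}\mu\|_1-\|P_{M^{-j}}\mu\|_1$ are nonnegative and their sum is at most $\|\mu\|_1$. Hence the left-hand side of
\eqref{L1} is at most $C(n+M^\kappa\sqrt n)\|\mu\|_1\leq Cn\|\mu\|_1$.

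By scaling we may take $R=3$, and then $F=F*(\psi_{1/(4N)}-\psi)$. Consider the subspace of those $\mu\in L_1$ for which
\eqref{gmu} holds with some $g\in L_1$; this $g$ is unique. By \eqref{L1}, the functional $\mu\mapsto\int Fg$ has norm at
most $C\|F\|_\infty\ln N/\ln\ln N$ on this subspace. The Hahn--Banach theorem gives a matrix field $A\in L_\infty$, with the
same bound, such that $\int\langle A,\mu\rangle=\int Fg$. Taking $\mu=gI$ we see that $\mathrm{tr}A=F$. Taking smooth
compactly supported $\mu$ with $\dv\mu=0$ we see that $A=Dv$ for a Lipschitz field $v$.

If $F$ is periodic, average the translates of $A$ over large boxes in the period lattice and pass to a weak$^*$ limit. This
is a periodic gradient with trace $F$. Its mean has trace zero, and after subtracting the mean we obtain the gradient of a
periodic field. In either case we finally replace $v$ by $v*\psi_{1/(4N)}$, which keeps the divergence and gives the bound
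for $D^2v$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm_bern}]
Let $g,\mu$ be trigonometric polynomials of degree at most $N$ with $\int g=0$ and $\nabla g=\dv\mu$. Put
$F=(\sgn g)*(\psi_{1/N'}-\psi)$, where $N'=2\pi\sqrt d\,N$. Then $\|F\|_\infty\leq C$ and $\|g\|_1=\int_{\T^d}gF$. By
Proposition \ref{prop:band} and \eqref{dual}, $\|g\|_1\leq C\|\mu\|_1\ln N/\ln\ln N$.

For $g=\partial_1\partial_2P$ we have $\partial_1g=\partial_2(\partial_1^2P)$ and $\partial_2g=\partial_1(\partial_2^2P)$,
which gives the bound for $K_N$. For $g=\partial_jw_i-\partial_iw_j$ and $S=Dw+(Dw)^T$ we have
$\partial_kg=\partial_jS_{ik}-\partial_iS_{jk}$, which gives the bound for $K_N'$.
\end{proof}

For $s\geq0$ and a bounded function $F$ let
\[
\ell_s:=\exp(s2^s),\qquad\ve_s(F):=\|F-F*\psi_{1/\ell_s}\|_\infty+\|F*\psi_{\ell_s}\|_\infty .
\]

\begin{lem}
\label{lem:sum}
Suppose that $\ve_s(F)\leq\ve_s$ for all $s\geq0$, where $\sum2^s\ve_s<\infty$. Then there is a $C^1$ field $v$ with
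$v(0)=0$, $\dv v=F$ and $\|Dv\|_\infty\leq C\sum2^s\ve_s$. The modulus of continuity of $Dv$ is bounded in terms of $d$ and
the sequence $(\ve_s)$. If $F$ is $\Z^d$-periodic, so is $v$.
\end{lem}

\begin{proof}
The function $F$ is the uniformly convergent sum, over $s\geq0$, of the functions $F*(\psi_{1/\ell_{s+1}}-\psi_{1/\ell_s})$
and $F*(\psi_{\ell_s}-\psi_{\ell_{s+1}})$. Both are bounded by $\ve_s+\ve_{s+1}$, and Proposition \ref{prop:band} applies to
them with $N=16\ell_{s+1}$. For this $N$ we have $\ln N/\ln\ln N\leq C2^s$. Normalize the resulting fields to vanish at $0$
and add them. The series of derivatives has the summable majorant $C2^s(\ve_s+\ve_{s+1})$, and the Lipschitz constant of each
term is bounded in terms of $s$ and this majorant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_div}(a)]
Concavity gives $\omega(t|y|)\leq(1+|y|)\omega(t)$, so $\|f-f*\psi_t\|_\infty\leq C\omega(t)$. Since $f$ is periodic with
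mean zero, $f*\psi_{\ell_s}=0$. Thus $\ve_s(f)\leq C\omega(1/\ell_s)$, and we conclude by Lemmas \ref{lem:series} and
\ref{lem:sum}.
\end{proof}

We pass to the Jacobian by a variant of Moser's flow \cite{Mo}. The divergence equation is solved in the target, so the
density is never differentiated.

\begin{prop}
\label{prop:flow}
Assume \eqref{cond}. Let $K\geq1$, and let $f\colon\R^d\to[1/K,K]$ satisfy
\[
|f(x)-f(y)|\leq K\omega(|x-y|),\qquad\Big|\int_Q(f-1)\Big|\leq K\omega(1/R)R^d
\]
for all $x,y$ and all cubes $Q$ of side $R\geq1$. Then $f=\det Du$ for a bi-Lipschitz $C^1$ diffeomorphism $u$ of $\R^d$. If
$f$ is $\Z^d$-periodic, then $u-\mathrm{id}$ can be chosen $\Z^d$-periodic.
\end{prop}

\begin{proof}
Constants may depend on $d$, $K$ and $\omega$. Let $f_t=1+t(f-1)$ for $0\leq t\leq1$. Suppose that $u$ is a $C^1$
diffeomorphism, that $u$ and $u^{-1}$ are $L$-Lipschitz, and that $J:=\det Du\geq1/(2K)$. Define
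\[
F:=\frac{f-1}{f_t}\circ u^{-1},\qquad G:=\frac{f-1}{J}\circ u^{-1},\qquad H[t,u]:=F+(G-F)*\psi .
\]
Then $H=H[t,u]$ satisfies $\|H\|_\infty\leq C_1$, with $C_1$ independent of $L$. We claim that
\begin{equation}
\label{epsH}
\ve_s(H)\leq C\omega(\ell_s^{-1/4})+C\mathbf 1_{\{\ell_s\leq L^4\}} .
\end{equation}
Only the case $\ell:=\ell_s>L^4$ needs proof. Then $\ell\geq2$, so
\[
H-H*\psi_{1/\ell}=F-F*\psi_{1/\ell},\qquad H*\psi_\ell=G*\psi_\ell .
\]
The first function is bounded by $C\omega(L/\ell)\leq C\omega(\ell^{-1/4})$. For the second, a change of variables gives
\[
G*\psi_\ell(y)=\int(f-1)\zeta,\qquad\zeta:=\psi_\ell(y-u(\cdot)),\qquad\|\zeta\|_1\leq C,\quad\|\nabla\zeta\|_1\leq CL/\ell .
\]
Split $f-1$ into its averages over the cubes of a grid of mesh $\sqrt\ell$ and the remainder. The hypothesis and \eqref{osc}
give $\|G*\psi_\ell\|_\infty\leq C\omega(\ell^{-1/2})+CL\ell^{-1/2}$. This proves \eqref{epsH}, because $t\leq C\omega(t)$ for
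$t\leq1$. By Lemmas \ref{lem:series} and \ref{lem:sum} there is a $C^1$ field $v$ with
\begin{equation}
\label{field}
v(0)=0,\qquad\dv v=H[t,u],\qquad\|Dv\|_\infty\leq C(1+\ln L).
\end{equation}

Suppose that we already have a bi-Lipschitz $C^1$ diffeomorphism $u_{t_0}$ with $u_{t_0}(0)=0$ and Jacobian $f_{t_0}$. For
$t_0=0$ it is the identity. We construct such maps for $t_0\leq t\leq t_0+\tau$, where $\tau=\min\{(\ln2)/C_1,1-t_0\}$.
Finitely many repetitions then reach $t=1$.

Divide the interval into equal steps of length $h$, with nodes $t_i$. On $[t_i,t_{i+1}]$ let $u_t$ be $u_{t_i}$ followed by
the flow, for time $t-t_i$, of the field $v_i$ given by \eqref{field} for $H[t_i,u_{t_i}]$. By Liouville's formula
$\det Du_t\geq e^{-C_1\tau}/K\geq1/(2K)$, so the scheme is well defined. By \eqref{field} the bi-Lipschitz constants at the
nodes satisfy
\[
1+\ln L_{i+1}\leq(1+Ch)(1+\ln L_i).
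\]
They are therefore bounded independently of $h$. By \eqref{epsH} and Lemma \ref{lem:sum}, all the $Dv_i$ are uniformly
bounded and have a common modulus of continuity. The equation $\partial_tDu_t=Dv_i(u_t)Du_t$ and Gronwall's inequality now
show that $u_t(x)$ and $Du_t(x)$ are bounded and equicontinuous on compact sets of $(t,x)$, uniformly in $h$.

Along a sequence $h\to0$, the maps $u_t$, $Du_t$ and $u_t^{-1}$ converge locally uniformly. The corresponding functions $F$,
$G$ and $H$ converge boundedly and locally uniformly. We keep the notation $u_t$ for the limit, and write $J_t,F_t,G_t$ for
the associated functions. Liouville's formula passes to the limit, and $F_t\circ u_t=\partial_t\ln f_t$. Hence
\[
\ln\frac{J_t}{f_t}=\int_{t_0}^t\big((G_r-F_r)*\psi\big)\circ u_r\de r .
\]
Since $\|G_r-F_r\|_\infty\leq C\|\ln(J_r/f_r)\|_\infty$, Gronwall's inequality gives $J_t=f_t$.

If $f$ and $u-\mathrm{id}$ are periodic, then so are $H[t,u]$ and $v$. Thus the construction preserves periodicity.
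\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_jac}(a)]
A bounded periodic $f$ with mean one satisfies $|\int_Q(f-1)|\leq CR^{d-1}\leq C\omega(1/R)R^d$. Proposition
\ref{prop:flow} gives a diffeomorphism of $\R^d$ which commutes with integer translations, and so descends to $\T^d$.
\end{proof}

\section{Separated nets}
\label{sec:nets}

Propositions \ref{prop:gain} and \ref{prop:flow} work equally well at large scales. The passage between nets and densities,
including the use of the marriage theorem, goes back to \cite{BK1,BK2,Mc}.

\begin{proof}[Proof of sufficiency in Theorem \ref{thm_nets}]
Assume \eqref{cond} and let $Y$ have discrepancy $O(\omega)$. For $T$ large enough, $f=\sum_{y\in Y}\varphi_T(\cdot-y)$ is
Lipschitz, bounded, and bounded away from zero. On a cube $Q$ of side $R\geq1$ its integral differs from $\#(Y\cap Q)$ by at
most $CR^{d-1}$. So Proposition \ref{prop:flow} gives a bi-Lipschitz diffeomorphism $u$ with Jacobian $f$. Put
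\[
p(y,z):=\int_{u^{-1}(z+[0,1)^d)}\varphi_T(x-y)\de x,\qquad y\in Y,\ z\in\Z^d .
\]
This matrix is doubly stochastic, and $p(y,z)>0$ implies $|u(y)-z|\leq C$. The bipartite graph $\{p>0\}$ is thus locally
finite and satisfies Hall's condition on both sides. By the marriage theorem there is a bijection $\pi\colon Y\to\Z^d$ with
$|\pi(y)-u(y)|\leq C$. Since both sets are separated, $\pi$ is bi-Lipschitz.
\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{thm_nets}]
Suppose that \eqref{cond} fails. Take $a_s$, $s_0$ and $t_s$ as in the proof of Theorem \ref{thm_jac}(b), see \eqref{ts}, and
reverse the order of the scales:
\[
f(x):=1+\sum_{s\geq s_0}a_sh_{2^s}(t_{s+1}x).
\]
Again $\frac12\leq f\leq\frac32$. The term with index $s$ has mean zero and period $1/t_{s+1}\leq1/\theta_s$. Its average over
a cube of side $R$ is therefore at most $Ca_s\min\{1,1/(R\theta_s)\}$ in modulus. By \eqref{as},
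$|\int_Q(f-1)|\leq C\omega(1/R)R^d$.

Cut each tube $\R\times(z+[0,1)^{d-1})$, $z\in\Z^{d-1}$, into consecutive boxes on which $f$ has integral one. Their lengths
lie between $\frac23$ and $2$. The centres of the boxes form a separated net $Y$ with discrepancy $O(\omega)$.

Assume that $\pi\colon Y\to\Z^d$ is a bi-Lipschitz bijection. Extend $\pi$ and $\pi^{-1}$ to Lipschitz maps $u$ and $w$ of
$\R^d$. Both $w\circ u$ and $u\circ w$ are at bounded distance from the identity. So $u$ and $w$ are proper, and $u$ has degree
$\pm1$. After a reflection of $\Z^d$ the degree is $1$.

We claim that $\|\det Du-f\|_{-1}<\infty$. Let $\zeta\in C_c^\infty$ and $\tilde\zeta=\zeta*\varphi$. Write $\approx$ for
equality up to $C\|\nabla\zeta\|_1$. For each fixed $r$ the oscillation of $\tilde\zeta$ on $B(x,r)$, integrated over
$x\in\R^d$ or summed over $x\in Y$, is at most $C_r\|\nabla\zeta\|_1$. Using this and the degree formula, we get
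\[
\int\tilde\zeta\det Du\approx\int(\tilde\zeta\circ w\circ u)\det Du=\int\tilde\zeta\circ w
\approx\sum_{z\in\Z^d}\tilde\zeta(w(z))=\sum_{y\in Y}\tilde\zeta(y)\approx\int\tilde\zeta f .
\]
The claim follows, since $\|\zeta-\tilde\zeta\|_1\leq\|\nabla\zeta\|_1$ and $\det Du-f$ is bounded.

For $s\geq s_0$, the Jacobian of $t_{s+1}u(\cdot/t_{s+1})$ has the form $a_sh_{2^s}+F+E$. Here $F$ collects the constant and
the terms with larger indices, so it is $1$-Lipschitz and bounded by $\frac32$. The function $E$ collects the terms with
smaller indices and the rescaled difference $\det Du-f$. By \eqref{osc} and the claim, $\|E\|_{-1}\leq C/N(2^s)$. Let
$\Lambda_s=\sup_x\|Du*\varphi_{1/t_s}(x)\|$. Proposition \ref{prop:gain} gives
\[
\Lambda_s\geq\Lambda_{s+1}+c2^sa_s-C2^{-s},\qquad s\geq s_0,
\]
with $c,C$ independent of $s$. Summing and using \eqref{as}, we find that $\Lambda_{s_0}=\infty$, which is impossible for a
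Lipschitz map. Hence $Y$ is not rectifiable.
\end{proof}

\end{document}
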